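\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Log--normal Darcy flow at large variance: a polynomial homogenisation scale in the plane and the exponent $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Darcy flow through a square with permeability $\exp(\sigma g)$, where $g$ is a Gaussian field with correlation length $\lambda$. The available estimates for this problem, in the analysis of multilevel Monte Carlo methods and in stochastic homogenisation, deteriorate exponentially as $\sigma$ grows. We show that the homogenisation scale is in fact polynomial in $\sigma$. For Mat\'ern, exponential and Gaussian covariances, the outflow and the pressure converge to their homogenised values as soon as $1/\lambda$ exceeds a power of $\sigma$, at an algebraic rate that does not depend on $\sigma$. For independent hexagonal cells we find the threshold up to constant factors: it is $1/\lambda\asymp\sigma^{4/3}$, as predicted by critical path analysis. The relative variance of the outflow tends to zero on one side of this threshold and to infinity on the other. As an application, bounded Lipschitz statistics of the logarithm of the outflow can be computed at a cost that is polynomial in $\sigma$ and independent of $\lambda$.
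\end{abstract}

\noindent{\bf Keywords:} log--normal random fields, high contrast, stochastic homogenisation, Monte Carlo methods, near--critical percolation, discontinuous coefficients.

\section{Introduction}

Monte Carlo and multilevel Monte Carlo (MLMC) methods \cite{giles} are standard tools for quantifying uncertainty in groundwater flow. The usual model is Darcy's law with a log--normal permeability $a=\exp(\sigma g)$, where $g$ is a Gaussian field with unit variance and correlation length $\lambda$. Three features make this model hard: $g$ is rough, $\lambda$ is small and $\sigma$ is large.

Building on \cite{cst,cgst}, Teckentrup, Scheichl, Giles and Ullmann \cite{tsgu} proved convergence of MLMC for rough and for discontinuous coefficients. They addressed the second feature by using smoother coefficients on the coarse levels, and they stressed the importance of the limit $\lambda\to0$. The third feature enters their bounds through moments of $\max a$ and $1/\min a$, which grow at least like $\exp(c\sigma^2)$. Real permeabilities span many orders of magnitude, so two basic questions remain. How small must $\lambda$ be before a coarse model describes the flow? And how large are the fluctuations that a sampling method has to average out?

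For fixed $\sigma$, homogenisation theory gives an answer. In the plane the effective permeability is the geometric mean \cite{keller,matheron,dykhne}, and Clozeau, Gloria and Qi \cite{cgq} obtained optimal rates of convergence. For a medium of contrast $\Theta$, Armstrong and Kuusi \cite{ak} proved that homogenisation sets in by the scale $\exp(C\log^2\Theta)$. Armstrong, Kuusi and Loher \cite{akl} recently reduced this to a power of $\Theta$. These results hold in all dimensions. However, the microscopic contrast of a log--normal field is $\EE[a]\,\EE[1/a]=e^{\sigma^2}$, so the resulting scale is still exponentially large.

A much smaller scale is expected in the physics literature. According to critical path analysis \cite{ahl}, the flow is controlled by the level sets of $g$ within $1/\sigma$ of the percolation threshold. The relevant length should then be the corresponding percolation correlation length, which is $\sigma^{4/3}$ in the plane \cite{se,shbf}. The rigorous versions of critical path analysis that we know of, such as \cite{kozlov}, concern the size of the effective coefficient and not this length.

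In this paper, we study the two--dimensional flow cell problem of \cite[\S3.5]{tsgu}. For all the covariance functions used there, we prove that the homogenisation scale lies between $\sigma$ and a power of $\sigma$. It is therefore polylogarithmic in the contrast. For a piecewise constant log--normal coefficient of the type in \cite[\S5.2]{tsgu}, we prove that the scale is $\sigma^{4/3}$, up to constant factors. To our knowledge, both results are new.

The paper is organised as follows. In \S2, we state the results and collect some facts about conductances. In \S3, we show that a lower bound on conductances at a single scale implies homogenisation, with constants that do not depend on the pointwise contrast. In \S4, we verify this bound for Gaussian fields and deduce the cost estimate. In \S5, we treat the discontinuous coefficient.

We write $b\lesssim c$ if $b/c$ is bounded by a constant that does not depend on $\sigma$, on the realisation or on any of the length scales involved. The constants $c,C>0$ have the same property and may change from line to line.

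\section{Background}
\subsection{Problem setting and main results}

We take the correlation length as the unit of length, and set $L:=1/\lambda$ and $D:=[0,L]^2$. With $a=\exp(\sigma g)$ and $\sigma\ge1$, the pressure $p$ is the weak solution of
\begin{equation}\label{mod}
-\nabla\cdot(a\nabla p)=0\ \text{ in }D,\qquad p|_{x_1=0}=1,\quad p|_{x_1=L}=0,\quad a\,\partial_2p=0\ \text{ for }x_2\in\{0,L\}.
\end{equation}
The quantity of interest is the total outflow $Q=\int_Da|\nabla p|^2$. It is unchanged if $D$ is rescaled to the unit square. For $a\equiv1$ we have $Q=1$ and $p=\bar p:=1-x_1/L$.

Our first model is $g=q*W$, where $W$ is white noise on $\RR^2$ and $q$ satisfies the following assumptions.
\begin{itemize}
\item[{\bf A1.}] $q\ge0$, $\|q\|_{L^2}=1$, and $q$ is invariant under the symmetries of the square.
\item[{\bf A2.}] $\|q(\cdot+z)-q\|_{L^2}\lesssim|z|^t$, for some $0<t\le1$.
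\item[{\bf A3.}] $\|q\|_{L^2(\{|x|>R\})}\lesssim e^{-cR}$.
\end{itemize}
These hold for every Mat\'ern covariance, where $q$ is a Bessel potential kernel, and so for the 2--norm exponential covariance. They also hold for the 1--norm exponential covariance, where $q(x)=cK_0(|x_1|)K_0(|x_2|)$, and for the Gaussian covariance.

\begin{theorem}\label{thm:gauss}
Let Assumptions A1--A3 hold. There are constants $\alpha,\kappa,C>0$, depending only on $q$, such that for all $\sigma\ge1$ and $L\ge C\sigma^\kappa$,
\[
\EE\big[(Q-1)^2\big]+\EE\big[\|p-\bar p\|^2_{L^\infty(D)}\big]\le C\,L^{-\alpha}.
\]
Conversely, $\PP[\log Q\ge\sigma/(CL)]\ge1/11$ for all $L\ge1$.
\end{theorem}

Our second model is discontinuous.
\begin{itemize}
\item[{\bf H.}] The plane is tiled by regular hexagons centred at the sites $z$ of the triangular lattice with unit spacing. On the hexagon of $z$ we have $g=g_z$, where the $g_z$ are independent standard Gaussian variables.
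\end{itemize}

\begin{theorem}\label{thm:hex}
Let Assumption H hold, and set $\xi:=\sigma^{4/3}$. There are absolute constants $\alpha,C,L_0>0$ such that the following holds for all $\sigma\ge1$.
\begin{enumerate}
\item[(i)] If $L\ge C\xi$, then
\[
\EE\big[(Q-1)^2\big]+\EE\big[\|p-\bar p\|^2_{L^\infty(D)}\big]\le C\,(\xi/L)^{\alpha}.
\]
\item[(ii)] If $L_0\le L\le\xi$, then $\log Q$ fluctuates on the scale $X:=(\xi/L)^{3/4}$. More precisely, for every $\eta>0$ there is $K_\eta$, and for every $K\ge1$ there is $c_K>0$, both independent of $\sigma$ and $L$, such that
\[
\PP\big[|\log Q|>K_\eta X\big]\le\eta,\qquad \PP\big[Q\ge c_Ke^{KX}\big]\ge c_K,\qquad \PP\big[Q^{-1}\ge c_Ke^{KX}\big]\ge c_K .
\]
Moreover, $\VV[Q]/\EE[Q]^2\to\infty$ as $L/\xi\to0$, uniformly in $L\ge L_0$.
\end{enumerate}
\end{theorem}

The ratio $\VV[Q]/\EE[Q]^2$ is the number of Monte Carlo samples needed to estimate $\EE[Q]$, per unit of inverse squared relative error. Theorem \ref{thm:hex} thus locates the transition at which plain sampling of the mean outflow becomes inefficient. Bounded statistics remain tractable on both sides.

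\begin{corollary}\label{cor:cost}
Let Assumptions A1--A3 hold, and let $\Phi:\RR\to[-1,1]$ be 1--Lipschitz. For all $\sigma,L\ge1$ and $0<\eps<1$, the value $\EE[\Phi(\log Q)]$ can be estimated with root mean square error $\eps$ using at most $C(\sigma/\eps)^C$ real arithmetic operations, Gaussian samples and function evaluations. The constant $C$ depends only on $q$.
\end{corollary}

\subsection{Conductances}

In this subsection, $a$ is any scalar coefficient such that $a$ and $1/a$ are locally bounded. We write $\cE_U(v):=\int_Ua|\nabla v|^2$, and we call weak solutions of $\nabla\cdot(a\nabla v)=0$ \emph{harmonic}. They are continuous and satisfy the maximum principle.

All rectangles are closed and parallel to the axes. Given a rectangle $U$ and a pair of opposite sides, its \emph{ends}, the \emph{conductance} $k(U;a)$ is the minimum of $\cE_U(v)$ over all $v\in H^1(U)$ that equal $0$ on one end and $1$ on the other. The minimiser is the \emph{potential} of $U$. It is continuous on $U$, by reflection, and takes values in $[0,1]$. We extend it by the constants $0$ and $1$ beyond the ends, to the infinite \emph{strip} of $U$. A \emph{crossing} is a curve in $U$ joining the ends. Note that $Q=k(D;a)$, and that $k$ is increasing and homogeneous of degree one in $a$.

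Let $k^\perp$ denote the conductance for the other pair of sides, and let $J$ be the rotation by $\pi/2$. If $u$ is the potential, then the stream function $\psi$, given by $\nabla\psi=Ja\nabla u$, is a multiple of the potential for the other pair and for the coefficient $1/a$, up to an additive constant. This gives Keller's identity \cite{keller},
\begin{equation}\label{dual}
k(U;a)\,k^\perp(U;1/a)=1 .
\end{equation}

\begin{lemma}\label{lem:cross}
(a) For every continuous $v\in H^1(U)$ there is a crossing $\gamma$ with
\[
\osc_\gamma v\le2\,\big(\cE_U(v)/k(U;a)\big)^{1/2}.
\]
(b) Let $P_1,\dots,P_m$ be distinct tiles of a square or regular hexagonal tiling, contained in the strip of $U$. Suppose that consecutive tiles share an edge, that $P_1$ and $P_m$ lie beyond opposite ends, and that $a\ge a_j$ on $P_j$. Then $1/k(U;a)\lesssim\sum1/a_j$, where the sum is over the tiles that meet $U$.
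\end{lemma}
\begin{proof}
(a) We may assume that $\cE_U(v)>0$. Suppose first that $v$ is smooth. Let $d(x)$ be the infimum of $\int|\nabla v|\,{\rm d}s$ over curves in $U$ from the first end to $x$, and let $d_0$ be the minimum of $d$ on the second end. Then $|\nabla d|\le|\nabla v|$. If $d_0>0$, testing with $\min(d/d_0,1)$ gives $d_0^2\le\cE_U(v)/k(U;a)$. The general case follows by approximating $v$ uniformly and in $H^1(U)$.

(b) The means of the potential $u$ over two edges of $P_j$ differ by at most $C\|\nabla u\|_{L^2(P_j)}$, and this inequality is scale invariant. Summing along the chain gives $1\lesssim\sum a_j^{-1/2}\cE_{P_j}(u)^{1/2}$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

For $0<\delta\le1$, we call a square of side $L$ \emph{$\delta$--homogeneous} if every rectangle in it with sides at least $\delta^{1/3}L/2$ has both conductances within a factor $e^{\pm\delta}$ of their values for $a\equiv1$.

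\begin{lemma}\label{lem:pressure}
If $D$ is $\delta$--homogeneous, then $|Q-1|\lesssim\delta$ and $\|p-\bar p\|_{L^\infty(D)}\lesssim\delta^{1/3}$.
\end{lemma}
\begin{proof}
The first claim is immediate. Cut $D$ into $m=\lceil\delta^{-1/3}\rceil$ equal vertical slices. Let $v$ be the function that minimises the energy in each slice and equals $\bar p$ on the vertical sides of all slices. Then $|v-\bar p|\le1/m$ and $\cE_D(v)\le e^\delta$. Hence $\cE_D(v-p)=\cE_D(v)-Q\lesssim\delta$.

By Lemma \ref{lem:cross}(a), $v-p$ has oscillation $\lesssim\delta^{1/2}$ on a horizontal crossing of $D$, and oscillation $\lesssim(m\delta)^{1/2}\lesssim\delta^{1/3}$ on a vertical crossing of each slice. The horizontal crossing meets all the vertical ones, and $v-p$ vanishes at its endpoints. Therefore $|p-\bar p|\lesssim\delta^{1/3}$ on all the vertical crossings. Every point of $D$ lies between two of these crossings, or Dirichlet sides, at horizontal distance at most $2L/m$. The claim follows from the maximum principle, which holds up to the no--flow boundary.
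\end{proof}

In particular, if $D$ is $\delta$--homogeneous with probability at least $1-\delta$, and if $\EE[Q^4]\lesssim1$, then
\begin{equation}\label{final}
\EE\big[(Q-1)^2\big]+\EE\big[\|p-\bar p\|_{L^\infty(D)}^2\big]\lesssim\delta^{1/2}.
\end{equation}

\section{Homogenisation from a single good scale}

Let $\cL$ be the square or the triangular lattice with unit spacing, and let $O$ be the rotation by $\pi/2$ or $\pi/3$, respectively. A \emph{medium of range $R\ge1$} is a coefficient of the form
\[
a(x)=\exp\Upsilon\Big(\int q(x,y)\,W({\rm d}y)\Big),
\]
with $a$ and $1/a$ locally bounded. Here $\Upsilon$ is an odd function, $q(x,y)=0$ for $|x-y|>R$, and $q$ is invariant when $O$, or a translation in $\cL$, is applied to both arguments. Note that $a$ and $1/a$ have the same law. Model H is a medium of range $2$.

A \emph{bar} of width $r$ is a $3r\times r$ rectangle, horizontal or vertical, whose ends are its short sides. It is \emph{$M$--good} if its conductance is at least $1/M$.

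\subsection{Bars and frames}

The first lemma is a block version of an argument of Grimmett and Kesten \cite{gk}.

\begin{lemma}\label{lem:peierls}
There are absolute constants $\eta_0,c_0,C_0>0$ with the following property. Let $r\ge R$, and suppose that each bar of width $r$ is $M$--good with probability at least $1-\eta$, where $\eta\le\eta_0$. Then each bar of width $s\ge C_0r$ is $C_0M$--good with probability at least $1-\eta^{c_0s/r}$.
\end{lemma}
\begin{proof}
Let $U$ be a horizontal bar of width $s$, with potential $u$. To each edge of the grid $2r\ZZ^2$ we attach the parallel bar of width $r$ centred at its midpoint. A site is \emph{good} if its four bars are $M$--good. Take $n\asymp s/r$ consecutive rows of sites whose bars lie in the strip of $U$. Take $m\lesssim n$ consecutive columns, such that the bars of the first and the last column lie beyond the two ends.

Sites that are congruent modulo $8r\ZZ^2$ are independent. Hence, among $j$ given sites, at least half are bad with probability at most $2^j(4\eta)^{j/32}$. There are at most $m8^j$ self--avoiding paths with $j$ sites that start in the top row, if diagonal steps are allowed. For small $\eta_0$, it follows that outside an event of probability $\eta^{n/64}$, every such path from top to bottom contains at least $n/2$ good sites. By planar duality and Menger's theorem, there are then at least $n/2$ disjoint nearest--neighbour paths of good sites from left to right.

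In each good bar $B$, choose a crossing on which $u$ has oscillation at most $2(M\cE_B(u))^{1/2}$. The four crossings at a good site form a connected set, and adjacent sites share a crossing. So along each path these oscillations add up to at least $1$. Summing over the paths gives
\[
n\lesssim\sum_B\big(M\cE_B(u)\big)^{1/2}\lesssim\big(mn\,M\,k(U;a)\big)^{1/2}.\qedhere
\]
\end{proof}

We say that a medium satisfies {\bf G}$(r,M)$ if $r\ge R$ and each bar of width $r$ is $M$--good with probability at least $1-\eta_0$.

The square $D$ contains a horizontal and a vertical bar $U_1,U_2$ of width $L/3$. By restriction and \eqref{dual},
\begin{equation}\label{bars}
Q\ge k(U_1;a)\qquad\text{and}\qquad 1/Q\ge k(U_2;1/a).
\end{equation}
Hence, under the hypotheses of Lemma \ref{lem:peierls} and for $L\ge3C_0r$,
\begin{equation}\label{tail}
\PP\big[|\log Q|>\log(C_0M)\big]\le2\,\eta^{c_0L/(3r)} .
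\end{equation}

Let $S(z,s):=z+[-s,s]^2$. The \emph{frame} $F(z,s)$ is the closure of $S(z,3s)\setminus S(z,s)$. It is the union of four bars of width $2s$. We call it \emph{$M$--good} if these four bars are $M$--good both for $a$ and for $1/a$. Planar estimates of the following kind were used for resistor networks in \cite{bdg}.

\begin{lemma}\label{lem:frame}
Let $F=F(z,s)$ be $M$--good.
\begin{enumerate}
\item[(a)] Every continuous $v\in H^1(F)$ has oscillation at most $8(M\cE_F(v))^{1/2}$ on some connected set that separates the two boundary components of $F$.
\item[(b)] There is $\chi\in H^1(\RR^2)$ with $0\le\chi\le1$, $\chi=1$ on $S(z,s)$, $\chi=0$ outside $S(z,3s)$ and $\cE_F(\chi)\le4M$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take the union of the four crossings from Lemma \ref{lem:cross}(a). For (b), note that by \eqref{dual} each bar has conductance at most $M$ between its long sides. Take the corresponding potential, equal to $0$ on the outer side, and extend it by $1$ to the rest of $S(z,3s)$. Let $\chi$ be the minimum of these four functions, extended by zero.
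\end{proof}

If $v$ is harmonic in $S(z,3s)$, then (a) and the maximum principle, and (b) and Caccioppoli's inequality, give
\begin{equation}\label{inner}
\big(\osc_{S(z,s)}v\big)^2\le64M\,\cE_F(v),\qquad \cE_{S(z,s)}(v)\le16M\big(\osc_{S(z,3s)}v\big)^2 .
\end{equation}
Similarly, if the frame lies in a torus $\TT$ and $v$ is harmonic in $\TT\setminus S(z,s)$, then
\begin{equation}\label{outer}
\big(\osc_{\TT\setminus S(z,3s)}v\big)^2\le64M\,\cE_F(v),\qquad \cE_{\TT\setminus S(z,3s)}(v)\le16M\big(\osc_{\TT\setminus S(z,s)}v\big)^2 .
\end{equation}
Now suppose that $F(z,s)$ and $F(z,3s)$ are both $M$--good. Then \eqref{inner} gives $\cE_{S(z,s)}(v)\le CM^2\cE_{F(z,3s)}(v)$, and \eqref{outer} gives $\cE_{\TT\setminus S(z,9s)}(v)\le CM^2\cE_{F(z,s)}(v)$. Filling the hole, we find $\vartheta=\vartheta(M)<1$ such that
\begin{equation}\label{hole}
\cE_{S(z,s)}(v)\le\vartheta\,\cE_{S(z,9s)}(v),\qquad \cE_{\TT\setminus S(z,9s)}(v)\le\vartheta\,\cE_{\TT\setminus S(z,s)}(v),
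\end{equation}
for $v$ harmonic in $S(z,9s)$ and in $\TT\setminus S(z,s)$, respectively.

\subsection{The periodic problem}

We can now prove the main result of this section. Combining a regularity estimate with a variance inequality is a classical strategy in homogenisation, see e.g.\ \cite{go}. Here, we have to do so without any pointwise bound on $a$.

\begin{proposition}\label{prop:hom}
For every $M\ge1$ there are $\alpha,C>0$, depending only on $M$, with the following property. If a medium satisfies {\bf G}$(r,M)$ and $\delta:=C(r/L)^\alpha\le1$, then each square of side $L$ is $\delta$--homogeneous with probability at least $1-\delta$.
\end{proposition}
\begin{proof}
In this proof, constants may depend on $M$, and we may assume that $L/r$ is large. Set
\[
\rho:=\lceil\sqrt{rL}\,\rceil,\qquad n:=\lceil4L/\rho\rceil,\qquad N:=n\rho,\qquad\TT:=\RR^2/N\cL ,
\]
so that $n\asymp\rho/r\asymp(L/r)^{1/2}$. After a translation in $\cL$, the square lies in $\{|x|\le N\}$. We replace $W$ by $N\cL$--periodic white noise. This does not change the law of $a$ on sets of diameter less than $N-2R$, and it preserves all the symmetries.

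For a unit vector $e$, let $u=e\cdot x+\phi$ minimise $\cE_\TT$ over periodic $\phi$ with mean zero. Define the symmetric matrix $A$ by $\cE_\TT(u)=|\TT|\,e\cdot Ae$. The stream function of $u$ is harmonic for $1/a$, with mean gradient $JAe$ and mean flux $Je$. So the matrix associated with $1/a$ is $JA^{-1}J^{-1}=A/\det A$.

Let $G$ be the event that all frames $F(z,s)$ with $z\in\rho\cL$ and $s=3^j\rho\le N/30$, $j\ge0$, are $C_0M$--good. It is invariant under translations in $\rho\cL$. By Lemma \ref{lem:peierls}, $\PP[G^c]\lesssim e^{-cn}$.

\emph{Step 1: estimates on $G$.} Let $\chi_z$ be the cut--off function of $F(z,\rho)$. The squares $S(z,\rho)$ cover the plane, so $\sum_z\chi_z\ge1$. The function $v=\sum_z(e\cdot z)\chi_z/\sum_z\chi_z$ is an admissible competitor, and $|\nabla v|\lesssim\rho\sum_z|\nabla\chi_z|$. Therefore $\cE_\TT(u)\lesssim n^2\rho^2=N^2$. The same holds for $1/a$, so the eigenvalues of $A$ lie in $[c,C]$.

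Iterating \eqref{hole} and using \eqref{inner}, we obtain $\beta=\beta(M)\in(0,1]$ such that
\begin{equation}\label{holder}
|\phi(x)-\phi(y)|\lesssim N\Big(\frac{|x-y|+\rho}{N}\Big)^{\beta}\qquad\text{for all }x,y .
\end{equation}
In particular, $\|\phi\|_{L^\infty}\lesssim N$. For the $n^2$ points $z\in\rho\cL/N\cL$, put $\omega_z:=\osc_{S(z,27\rho)}u$. Then \eqref{inner} and \eqref{holder} give
\begin{equation}\label{omega}
\sum_z\omega_z^2\lesssim N^2,\qquad\max_z\omega_z\lesssim Nn^{-\beta}.
\end{equation}

\emph{Step 2: resampling one block.} Resample the noise in the Voronoi cell of $z$ in $\rho\cL$, and mark the resulting objects with a prime. We have $a=a'$ outside $S(z,3\rho)$. We work on $G\cap G'$ and put $\Omega:=\omega_z+\omega_z'$.

Let $\chi$ be the cut--off function of $F(z,3\rho)$, and let $\tilde u:=u-\chi\,(u-u(z))$. This function is constant on $S(z,3\rho)$, so it has the same energy for $a$ and $a'$. By orthogonality and \eqref{inner},
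\[
\cE'_\TT(\tilde u)=\cE_\TT(u)+\cE_\TT\big(\chi\,(u-u(z))\big)\le\cE_\TT(u)+C\omega_z^2 .
\]
Since $\cE'_\TT(u')\le\cE'_\TT(\tilde u)$, and since the roles of $a$ and $a'$ can be exchanged, we get
\begin{equation}\label{dA}
|\cE_\TT(u)-\cE'_\TT(u')|\lesssim\Omega^2 .
\end{equation}
Consequently, $\cE'_\TT(\tilde u-u')=\cE'_\TT(\tilde u)-\cE'_\TT(u')\lesssim\Omega^2$.

The periodic function $w:=\phi-\phi'$ is harmonic outside $S(z,3\rho)$, and it equals $\tilde u-u'$ outside $S(z,9\rho)$. Hence, by \eqref{outer} and \eqref{hole},
\[
\osc_{\TT\setminus S(z,s)}w\lesssim(\rho/s)^\beta\,\Omega\qquad\text{for }27\rho\le s\le cN .
\]
On $S(z,27\rho)$ the oscillation of $w$ is at most $\Omega$, so $\osc_\TT w\lesssim\Omega$. Let $\|\cdot\|$ be the $L^2$--norm for the normalised measure on $\TT$. Since $w$ has mean zero, the choice $s=(\rho N)^{1/2}$ gives
\begin{equation}\label{dphi}
\|w\|^2\lesssim\big((\rho/s)^{2\beta}+(s/N)^2\big)\,\Omega^2\lesssim n^{-\beta}\,\Omega^2 .
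\end{equation}

\emph{Step 3: concentration.} We apply the Efron--Stein inequality, with the $n^2$ blocks of noise as independent variables, to $1_G\,e\cdot Ae$ and to the Hilbert space valued variable $f:=1_G\,\phi/N$. Both are bounded, so the complements of the events $G\cap G'$ contribute at most $Cn^2e^{-cn}$. The variables $1_{G'}\omega_z'$ and $1_G\omega_z$ have the same law. Thus \eqref{omega}--\eqref{dphi} give
\[
\VV[1_G\,e\cdot Ae]\lesssim n^{-2\beta},\qquad\EE\|f-\EE f\|^2\lesssim n^{-\beta}.
\]
The function $\EE f$ is $\rho\cL$--periodic and has mean zero, so $|\EE f|\lesssim n^{-\beta}$ by \eqref{holder}. Hence, with probability at least $1-Cn^{-\beta/2}$, the event $G$ holds and $\|f\|\le n^{-\beta/4}$. Averaging over discs of radius $Nn^{-\beta/8}$ and using \eqref{holder}, we then have
\begin{equation}\label{sub}
\|\phi\|_{L^\infty}\lesssim Nn^{-\beta^2/8}.
\end{equation}

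Using three directions $e$, we also see that $|A-\bar A|\le n^{-\beta/2}$ with probability at least $1-Cn^{-\beta}$, where $\bar A:=\EE[1_GA]$. The matrices $A$, $OAO^T$ and $A/\det A$ have the same law. It follows that $\bar A$ is within $Cn^{-\beta/2}$ of both $O\bar AO^T$ and $\bar A/\det\bar A$. The first bound controls the traceless part of $\bar A$, and the second controls $\det\bar A-1$. Therefore $|\bar A-I|\lesssim n^{-\beta/2}$.

\emph{Step 4: conductances.} Take $e=e_1$, let $\psi$ be the stream function of $u$, and put $\Psi:=(u,\psi)$. The periodic part of $\psi$ is a combination, with bounded coefficients, of the two functions $\phi$ associated with $1/a$. These also satisfy \eqref{sub}. So, with probability at least $1-Cn^{-\beta/2}$,
\[
|\Psi(x)-x|\le\epsilon N\quad\text{for }|x|\le N,\qquad\text{where }\epsilon:=Cn^{-\beta^2/8}.
\]
Moreover,
\[
\det\nabla\Psi=a|\nabla u|^2=a^{-1}|\nabla\psi|^2 .
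\]
The map $\Psi$ is the sum of a linear map with positive determinant and a continuous periodic $H^1$ map. By mollification and the degree formula, $\int\zeta(\Psi)\det\nabla\Psi=\int\zeta$ for all $\zeta\in C_c(\RR^2)$. For a rectangle $U$ in our square, of length $l_1$ and height $l_2$, this implies
\[
\int_U\det\nabla\Psi\le(l_1+2\epsilon N)(l_2+2\epsilon N)=:V .
\]
Truncating and rescaling $u$ and $\psi$ gives admissible test functions. If $l_1,l_2>2\epsilon N$, and with the vertical sides as ends, we obtain
\[
k(U;a)\le\frac{V}{(l_1-2\epsilon N)^2},\qquad k^\perp(U;1/a)\le\frac{V}{(l_2-2\epsilon N)^2}.
\]
By \eqref{dual}, $k(U;a)=(l_2/l_1)\big(1+O(\epsilon N/\min(l_1,l_2))\big)$. The same argument for $1/a$, together with \eqref{dual}, gives the corresponding estimate for $k^\perp(U;a)$. The square is therefore $\delta$--homogeneous with $\delta=C\epsilon^{3/4}$, outside an event of probability at most $\delta$.
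\end{proof}

\section{Gaussian coefficients}

Let Assumptions A1--A3 hold. For $R$ larger than a constant $R_0$, let $q_R$ be the product of $q$ with a smooth radial cut--off function at scale $R$, which equals $1$ for $|x|\le R/2$ and $0$ for $|x|\ge R$. In \S\ref{sec:perc} and \S\ref{sec:trunc} we work with $g_R:=q_R*W$ and $a:=\exp(\sigma g_R)$, which is a medium of range $R$. We put
\[
\Pi:=\sigma R,\qquad h:=\Pi^{-2/t}.
\]
The kernels $q_R$ satisfy A2 uniformly in $R$. By Dudley's bound and Gaussian concentration, on any square of side $s\ge1$,
\begin{equation}\label{modulus}
\sigma\,|g_R(x)-g_R(y)|\le1\qquad\text{whenever }|x-y|\le10h,
\end{equation}
outside an event of probability at most $C(s/h)^2e^{-c\Pi^2}$.

\subsection{Level sets}\label{sec:perc}

We first show that percolation reduces the contrast from exponential to polynomial. The argument adapts the randomised algorithm method of Muirhead and Vanneuville \cite{mv} to rough fields. It uses two known results.

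The first is the theorem of K\"ohler-Schindler and Tassion \cite{kst}. Consider a positively associated bond percolation measure on $\ZZ^2$ that is invariant under the lattice symmetries. The probability of crossing a rectangle the long way is at least $\psi(\text{probability of crossing it the short way})$, where $\psi$ is an increasing homeomorphism of $[0,1]$ that depends only on the aspect ratio.

The second is the two--function inequality of O'Donnell, Saks, Schramm and Servedio \cite{osss}, whose proof applies to any finite product of probability spaces. Suppose that a randomised algorithm determines an event $E$, and that it reveals coordinate $i$ with probability $\delta_i$. Let $\theta$ be integrable, and let $\theta^{(i)}$ be obtained by resampling coordinate $i$. Then
\begin{equation}\label{osss}
|{\rm Cov}(1_E,\theta)|\le\sum_i\delta_i\,\EE|\theta-\theta^{(i)}| .
\end{equation}

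\begin{lemma}\label{lem:level}
The medium $a$ satisfies {\bf G}$(\ell,M_1)$ for some $\ell,M_1\le\Pi^C$.
\end{lemma}
\begin{proof}
Give each edge of $h\ZZ^2$ the value of $g_R$ at its midpoint, and call it open if this value is non--negative. This model has the lattice symmetries. It is positively associated, because the covariance is non--negative \cite{pitt}. It is also self--dual, because dual edges have the same midpoints and $-g_R$ has the same law as $g_R$.

Hence rectangles of aspect ratio at least $2$ are crossed the short way with probability at least $1/2$. By \cite{kst}, rectangles of fixed aspect ratio have long open crossings, and long dual crossings, with probability at least $c$. Placing dual circuits in independent annuli, we find $\gamma\in(0,1)$ such that an open path joins a square of side $CR$ to distance $s$ with probability $\lesssim(R/s)^\gamma$.

Let $U$ be a bar of width $\ell\ge R$. Let $U'$ be a lattice rectangle with the same centre and with dimensions $4\ell\times\ell/2$, both up to $O(h)$. Let $\theta$ be the maximum, over all lattice paths crossing $U'$ lengthwise, of the smallest value on the path. The event $E:=\{\theta\ge0\}$ has probability at least $c$.

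As coordinates we take the restrictions of $W$ to a grid of squares $B$ of side $R$. To determine $E$, choose a lattice column of $U'$ uniformly at random and explore the open clusters in $U'$ that meet it, revealing the squares needed to evaluate each edge. A square is revealed only if such a cluster comes within distance $CR$ of it. Averaging over the column, we get $\delta_B\lesssim(R/\ell)^\gamma$.

The variable $\theta$ is a continuous, piecewise linear function of finitely many Gaussian variables. Almost surely, its gradient with respect to $W$ is a translate of $q_R$. The support of this translate meets at most nine squares, so the $L^2(B)$--norms of the gradient sum to at most $3$. The Gaussian $L^1$--Poincar\'e inequality, applied in each square, gives $\sum_B\EE|\theta-\theta^{(B)}|\lesssim1$. By \eqref{osss},
\[
\PP[E]\,\EE[\theta_-]\le\PP[E]\,\EE[\theta_-]+\PP[E^c]\,\EE[\theta_+]={\rm Cov}(1_E,\theta)\lesssim(R/\ell)^\gamma .
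\]
For $\ell=R(C\sigma)^{1/\gamma}$, Markov's inequality now gives $\PP[\theta<-1/\sigma]\le\eta_0/2$.

If $\theta\ge-1/\sigma$ and \eqref{modulus} holds on the $h$--neighbourhood of $U'$, then $a\ge e^{-2}$ on a chain of at most $C(\ell/h)^2$ squares of side $h$ along $U'$. Lemma \ref{lem:cross}(b) shows that $U$ is $M_1$--good with $M_1=C(\ell/h)^2$.
\end{proof}

\subsection{Level dependent truncations of the contrast}\label{sec:trunc}

The constants in Proposition \ref{prop:hom} depend on $M$, so we cannot apply it with $M=M_1$. Instead, we raise the contrast by a bounded factor at a time, and homogenise after each step. Iterations that alternate between adding disorder and homogenising appear, for example, in \cite{abk}.

\begin{proposition}\label{prop:good}
If $R_0$ is large enough, then $a$ satisfies {\bf G}$(r,14)$ for some $r\le\Pi^{C}$.
\end{proposition}
\begin{proof}
For integers $T\ge0$, let $a_T:=\max(e^{-T},\min(a,e^T))$. This is again a medium of range $R$. By Proposition \ref{prop:hom}, there is an absolute constant $K\ge2$ such that {\bf G}$(r,4e)$ implies the following. Each bar of width $Kr$ has conductance at least $1/4$, and its middle half (of dimensions $3Kr\times Kr/2$) has conductance at least $1/7$, with probability at least $1-\eta_0/2$.

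Since $a_0\equiv1$ and $a_{T+1}\ge a_T/e$, it follows by induction that $a_T$ satisfies {\bf G}$(K^TR,4e)$ for every $T$. Let
\[
T:=\lceil C_1\log\Pi\rceil,\qquad r:=K^{T+1}R,
\]
where $C_1$ is chosen below. Let $U$ be a bar of width $r$, and let $U'$ be its middle half. Then $k(U';a_T)\ge1/7$ with probability at least $1-\eta_0/2$.

It remains to remove the truncation. Put $s:=\Pi\ell$, with $\ell$ from Lemma \ref{lem:level}, and take $C_1$ so large that $r\ge100s$. By Lemmas \ref{lem:level} and \ref{lem:peierls}, all frames $F(z,s)$ with $z\in s\ZZ^2$ and ${\rm dist}(z,U')\le2s$ are $C_0M_1$--good, outside an event of probability $Cr^2e^{-c\Pi}$. We also assume \eqref{modulus} in the unit neighbourhood of $U$. Since $r$ is at most a power of $\Pi\ge R_0$, the two exceptional events have total probability at most $\eta_0/2$ when $R_0$ is large.

Let $u$ be the potential of $U$ for $a$, extended to the strip. The extension still satisfies the maximum principle on bounded open subsets of the strip. Indeed, if such a set meets one of the two half--strips on which $u$ is constant, then so does its boundary. Hence Lemma \ref{lem:frame}(a) gives
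\[
\big(\osc_{S(z,s)}u\big)^2\lesssim M_1\,\cE_{S(z,3s)}(u)
\]
for the above points $z$.

Next, cover $U'$ by a grid of squares $B$ of side $h$. By \eqref{modulus}, $a$ varies by at most a factor $e$ on the concentric square $3B$. Caccioppoli's inequality gives $\int_B|\nabla u|^2\lesssim(\osc_{3B}u)^2$. This also holds near the ends, where we subtract the boundary value. Each $3B$ lies in one of the squares $S(z,s)$, and so
\[
\int_{U'}|\nabla u|^2\le C(s/h)^2M_1\,k(U;a)\le\Pi^{C_2}\,k(U;a).
\]
Here $C_2$ does not depend on $C_1$, and we may take $C_1\ge C_2$. Since $a_T\le a+e^{-T}$, testing with $u$ gives
\[
\tfrac17\le k(U';a_T)\le\big(1+e^{-T}\Pi^{C_2}\big)\,k(U;a)\le2\,k(U;a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Take $R=\log^2L$. If $\kappa$ and $C$ are large and $L\ge C\sigma^\kappa$, then $R\ge R_0$ and $\sigma^2\le L^{1/4}$, and the scale in Proposition \ref{prop:good} satisfies $r\le\sqrt L$. By Proposition \ref{prop:hom}, $D$ is $\delta$--homogeneous for $\exp(\sigma g_R)$ with probability at least $1-\delta$, where $\delta=CL^{-c}$.

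Let $Q_R$ be the corresponding outflow. By \eqref{tail}, $\PP[Q_R>14C_0]\le2e^{-c\sqrt L}$. Testing with $\bar p$ and using Jensen's inequality, $\EE[Q_R^{16}]\le e^{128\sigma^2}$. The Cauchy--Schwarz inequality then gives $\EE[Q_R^8]\lesssim1$.

By A2 and A3, the field $g-g_R$ has variance $\lesssim e^{-cR}$, and its increments have variance $\lesssim\min(|x-y|^{2t},e^{-cR})$. By Dudley's bound and Gaussian concentration, $Z:=\sigma\|g-g_R\|_{L^\infty(D)}$ satisfies $\EE[e^{LZ}]\le2$ for large $L$. Passing from $g_R$ to $g$ changes all conductances in $D$ by at most a factor $e^{\pm Z}$. So $\EE[Q^4]\lesssim1$, and the homogeneity statement holds for $\exp(\sigma g)$ with $\delta+2L^{-1/2}$ in place of $\delta$. The first claim follows from \eqref{final}.

For the converse, \eqref{dual} and A1 show that $Q$ and $1/Q$ have the same law. Thus $\PP[Q\ge1]\ge1/2$. Let $f$ be the indicator function of a fixed--width neighbourhood of $D$, normalised in $L^2$. If the width is large enough, then $q*f\ge c/L$ on $D$, and replacing $W$ by $W+f$ increases $\log Q$ by at least $c\sigma/L$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give $\PP[\log Q\ge c\sigma/L]\ge e^{-1}\PP[Q\ge1]^2\ge1/11$.
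\end{proof}

\subsection{Finite elements and computational cost}

\begin{proof}[Proof of Corollary \ref{cor:cost}]
If $L\ge C(\sigma/\eps)^C$, we return $\Phi(0)$. Theorem \ref{thm:gauss} bounds the error by $\eps$, because $\min(2,|\log Q|)\lesssim|Q-1|$.

Otherwise, we use linear finite elements on a uniform triangulation with mesh width $h$, now a free parameter, and we evaluate $a$ at the centroids. Let $Q_h$ be the minimal discrete energy. Fix $0<s<t$, and put $H:=1+\sigma[g]_{C^s(D)}$, where the bracket is the H\"older seminorm. We claim that
\begin{equation}\label{fe}
|\log Q_h-\log Q|\lesssim Hh^s\qquad\text{if }Hh^s\le c .
\end{equation}

To see this, extend the problem by reflection and cover $D$ by squares $B$ of side $h_0:=H^{-1/s}$. After rescaling $3B$ to unit size and dividing $a$ by a constant, both $\|a\|_{C^s}$ and $\|1/a\|_{L^\infty}$ are bounded by absolute constants. The interior Schauder estimate gives $h_0^{1+s}[\nabla p]_{C^s(2B)}\lesssim\|\nabla p\|_{L^2(3B)}$. Summing over $B$, the nodal interpolant satisfies $\cE_D(p-I_hp)\lesssim(h/h_0)^{2s}Q$. With exact integration, the discrete energy therefore lies between $Q$ and $(1+CH^2h^{2s})Q$. The centroid rule changes $a$ by at most a factor $\exp(\pm CHh^s)$. This proves \eqref{fe}.

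Since $\EE[H]\lesssim\sigma L$ and $\Phi$ is bounded, the bias of $\Phi(\log Q_h)$ is at most $C\sigma Lh^s$. We choose $h$ so that this is at most $\eps/2$, and we average $O(\eps^{-2})$ samples. With Cholesky factorisation for the field and a direct solver, each sample costs $O((L/h)^6)$. The total cost is polynomial in $\sigma/\eps$.
\end{proof}

\section{Discontinuous coefficients and the exponent $4/3$}

We now prove Theorem \ref{thm:hex}. The argument of \S4 loses powers of $\sigma$ in several places. For Model H, we can show directly that $M$ is bounded at the scale $\xi=\sigma^{4/3}$.

\subsection{Near--critical percolation}

Call a site $z$ \emph{$y$--open} if $g_z\ge y$. This defines site percolation on the triangular lattice, which is critical at $y=0$. At criticality, the probability of four alternating arms from a site to distance $n$ is of order $n^{-5/4}$. The exponent is due to Smirnov and Werner \cite{sw}, and the estimate up to constants to Du, Gao, Li and Zhuang \cite{dglz}. By Kesten's scaling relation \cite{kesten,nolin}, the characteristic length at level $y$ is thus of order $|y|^{-4/3}$, for $|y|\le1$.

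We use the following standard consequences. The first two concern rectangles of fixed shape and size $n\ge n_0$, where $n_0$ is a large absolute constant; see \cite{kesten,nolin}.
\begin{itemize}
\item[{\bf P1.}] For every $K$, the probability of a $Kn^{-3/4}$--open crossing is bounded below by a positive constant that does not depend on $n$.
\item[{\bf P2.}] As $K\to\infty$, the probability of a $(-Kn^{-3/4})$--open crossing tends to $1$, and that of a $Kn^{-3/4}$--open crossing tends to $0$, uniformly in $n$.
\item[{\bf P3.}] For $y>0$, let $\mathcal A_z(y)$ be the event that there are four disjoint paths from the neighbours of $z$ to distance $y^{-4/3}/2$, avoiding $z$, on which alternately $g\ge-y$ and $g\le y$. Then $\PP[\mathcal A_z(y)]\lesssim y^{5/3}$.
\end{itemize}
Property P3 is the stability of the four--arm probability in the near--critical window, in the form proved by Garban, Pete and Schramm \cite{gps,gpsmst}. For $y\ge c$ it is trivial, and we take $\mathcal A_z(y)$ to be the sure event when the distance is less than $2$. Note that $\mathcal A_z(y)$ is independent of $g_z$.

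\subsection{The resistance of a critical path}

A $y$--open crossing has conductance at least $e^{\sigma y}$ divided by its length, up to a constant. The next lemma removes the factor of the length. The idea of counting the sites of an optimal path by four--arm events is familiar from critical first passage percolation \cite{dlw}.

\begin{lemma}\label{lem:key}
For every $K\ge1$ and $\eta>0$ there is $c>0$ such that the following holds. Let $n_0\le n\le\xi$ and $|y_0|\le Kn^{-3/4}$. Let $U$ be a bar of width $n$, and let $U'$ be the parallel $5n\times n/3$ rectangle with the same centre. Then
\[
\PP\big[\,U'\text{ has a long $y_0$--open crossing, and }k(U;a)<c\,e^{\sigma y_0}\big]\le\eta .
\]
\end{lemma}
\begin{proof}
By P2, applied to a bounded number of rectangles, we can choose $K_1=K_1(K,\eta)\ge K$ with the following property. With $y_1:=K_1n^{-3/4}$, all clusters of $\{g>y_1\}$ that come within distance $2$ of $U'$ have diameter at most $n/10$, outside an event of probability $\eta/2$.

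Suppose that this holds, and that $\gamma_0$ is a long $y_0$--open crossing of $U'$. Let $\mathcal H$ be the union of $\gamma_0$ and of all clusters of $\{g>y_1\}$ that meet it or are adjacent to it. All sites of $\mathcal H$ are $y_0$--open, and their hexagons lie in the strip of $U$. Rank the sites of $\mathcal H$ in decreasing order of $g$. Among the self--avoiding paths in $\mathcal H$ with the same endpoints as $\gamma_0$, let $\gamma$ minimise $\sum_{z\in\gamma}2^{{\rm rank}(z)}$.

Let $z\in\gamma$ be a site whose hexagon meets $U$, and put $y:=\max(g_z,y_1)$. We claim that $\mathcal A_z(y)$ holds. Let $\gamma_-$ and $\gamma_+$ be the parts of $\gamma$ before and after $z$. Colour these two parts and the set $\{g>y\}$ black, and colour all other sites, except $z$, white.

Suppose that a black path joins $\gamma_-$ to $\gamma_+$. It contains a segment from $\gamma_-$ to $\gamma_+$ whose interior sites, if any, all have $g>y$. These sites belong to $\mathcal H$ and have smaller rank than $z$, so their total weight is less than $2^{{\rm rank}(z)}$. Using this segment to bypass $z$ contradicts the choice of $\gamma$.

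Hence $\gamma_-$ and $\gamma_+$ lie in different black clusters. Both reach distance $n/2\ge y^{-4/3}/2$ from $z$. By planar duality, two white arms from neighbours of $z$ separate them. We have $g\le y$ on the white arms and $g\ge y_0\ge-y$ on $\gamma$, which proves the claim.

By Lemma \ref{lem:cross}(b), it follows that $e^{\sigma y_0}/k(U;a)\lesssim Y$, where
\[
Y:=\sum_ze^{-\sigma(g_z-y_0)}\,1_{\{g_z\ge y_0\}}\,1_{\mathcal A_z(\max(g_z,y_1))},
\]
and the sum is over all sites whose hexagons meet $U$. We condition on $g_z$ and use P3 and the boundedness of the Gaussian density. Since $y_0\le y_1$ and $1/\sigma\le n^{-3/4}\le y_1$,
\[
\EE[Y]\lesssim n^2\int_0^\infty e^{-\sigma x}(y_1+x)^{5/3}\,{\rm d}x\lesssim n^2y_1^{8/3}=K_1^{8/3}.
\]
Markov's inequality completes the proof.
\end{proof}

Together with P2, the lemma shows that for every $\eta>0$ there is $K_\eta$ such that each bar $U$ of width $n\in[n_0,\xi]$ satisfies
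\begin{equation}\label{lower}
\PP\big[k(U;a)<\exp(-K_\eta\,\sigma n^{-3/4})\big]\le\eta .
\end{equation}
Here we used $\sigma n^{-3/4}\ge1$ to absorb the constant $c$.

\begin{proof}[Proof of Theorem \ref{thm:hex}]
(i) Let $\tau\ge1$. If $\tau\le\sigma n_0^{-3/4}$, then \eqref{lower} with $n=\xi\tau^{-4/3}$ shows that {\bf G}$(n,e^{C\tau})$ holds. If $\tau>\sigma n_0^{-3/4}$, we use $k(U;a)\ge\frac13\min_Ua$ and the Gaussian tail. For large $C$, a bar of width $n_0$ is then $e^{C\tau}$--good outside an event of probability $\min(\eta_0,e^{-\tau/\sigma})$.

The case $\tau=1$ gives {\bf G}$(r,M)$ with $r\le n_0\xi$ and an absolute constant $M$. By Proposition \ref{prop:hom}, $D$ is $\delta$--homogeneous with probability at least $1-\delta$, where $\delta=C(\xi/L)^c$. For general $\tau$ and $L\ge C\xi$, \eqref{tail} gives in both cases
\[
\PP\big[|\log Q|>C\tau\big]\le2\exp(-c\,\tau L/\xi).
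\]
Hence $\EE[Q^4]\lesssim1$ once $L/\xi$ is large enough, and the claim follows from \eqref{final}.

(ii) Let $L_0:=3n_0$. We use \eqref{bars} with $n=L/3$, recalling that $1/a$ has the same law as $a$. The first inequality then follows from \eqref{lower}. For the other two, apply Lemma \ref{lem:key} with $y_0=Kn^{-3/4}$, and with $\eta$ equal to half the lower bound in P1.

Finally, suppose that $\EE[Q^2]\le B\,\EE[Q]^2$. By the Paley--Zygmund inequality, $Q\ge\EE[Q]/2$ with probability at least $1/(4B)$. Taking $K:=\max(1,K_\eta)$ with $\eta=1/(8B)$, we deduce that $\EE[Q]\le2e^{KX}$. On the other hand, $\EE[Q]\ge c_{2K}^2\,e^{2KX}$. So $X$ is bounded by a constant that depends only on $B$, which proves the last assertion.
\end{proof}

\section{Conclusions and Further Work}

For the planar log--normal flow cell, the exponential dependence on $\sigma$ in existing estimates does not reflect the scale at which the medium homogenises. For the standard covariance functions, a constant coefficient is an accurate coarse model once $1/\lambda$ exceeds a power of $\sigma$. For independent cells, the threshold is $\sigma^{4/3}$.

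Several questions remain open. Our exponent $\kappa$ for continuous Gaussian fields is far from the expected value $4/3$, and a sharp result would need a near--critical theory for their level sets. We have also not optimised the rate $\alpha$. For Model H, we expect $\VV[Q]\asymp(\xi/L)^2$ above the threshold. The exponent in Corollary \ref{cor:cost} comes from single level sampling, and a multilevel estimator should reduce it. Finally, the proofs rely on planar duality throughout, and they do not extend to three dimensions.

\begin{thebibliography}{99}\small
\bibitem{ahl} V. Ambegaokar, B. I. Halperin and J. S. Langer. Hopping conductivity in disordered systems. \emph{Phys. Rev. B} 4, 1971.
\bibitem{abk} S. Armstrong, A. Bou-Rabee and T. Kuusi. Anomalous scaling limit of a Brownian particle in a log-correlated potential. arXiv:2610.12335, 2026.
\bibitem{ak} S. Armstrong and T. Kuusi. Renormalization group and elliptic homogenization in high contrast. \emph{Invent. Math.}, 2025.
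\bibitem{akl} S. Armstrong, T. Kuusi and A. Loher. Homogenization at a polynomial scale in high contrast. arXiv:2609.27647, 2026.
\bibitem{bdg} M. Biskup, J. Ding and S. Goswami. Return probability and recurrence for the random walk driven by two-dimensional Gaussian free field. \emph{Comm. Math. Phys.} 373, 2020.
\bibitem{cst} J. Charrier, R. Scheichl and A. L. Teckentrup. Finite element error analysis of elliptic PDEs with random coefficients and its application to multilevel Monte Carlo methods. \emph{SIAM J. Numer. Anal.} 51, 2013.
\bibitem{cgst} K. A. Cliffe, M. B. Giles, R. Scheichl and A. L. Teckentrup. Multilevel Monte Carlo methods and applications to elliptic PDEs with random coefficients. \emph{Comput. Vis. Sci.} 14, 2011.
\bibitem{cgq} N. Clozeau, A. Gloria and S. Qi. Quantitative homogenization for log-normal coefficients. arXiv:2403.00168, 2024.
\bibitem{dlw} M. Damron, W.-K. Lam and X. Wang. Asymptotics for 2D critical first passage percolation. \emph{Ann. Probab.} 45, 2017.
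\bibitem{dglz} H. Du, Y. Gao, X. Li and Z. Zhuang. Sharp asymptotics for arm probabilities in critical planar percolation. \emph{Comm. Math. Phys.} 405, 2024.
\bibitem{dykhne} A. M. Dykhne. Conductivity of a two-dimensional two-phase system. \emph{Soviet Phys. JETP} 32, 1971.
\bibitem{gps} C. Garban, G. Pete and O. Schramm. The scaling limits of near-critical and dynamical percolation. \emph{J. Eur. Math. Soc.} 20, 2018.
\bibitem{gpsmst} C. Garban, G. Pete and O. Schramm. The scaling limits of the minimal spanning tree and invasion percolation in the plane. \emph{Ann. Probab.} 46, 2018.
\bibitem{giles} M. B. Giles. Multilevel Monte Carlo path simulation. \emph{Oper. Res.} 56, 2008.
\bibitem{go} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.
\bibitem{gk} G. Grimmett and H. Kesten. First-passage percolation, network flows and electrical resistances. \emph{Z. Wahrsch. Verw. Gebiete} 66, 1984.
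\bibitem{keller} J. B. Keller. A theorem on the conductivity of a composite medium. \emph{J. Math. Phys.} 5, 1964.
\bibitem{kesten} H. Kesten. Scaling relations for 2D-percolation. \emph{Comm. Math. Phys.} 109, 1987.
\bibitem{kst} L. K\"ohler-Schindler and V. Tassion. Crossing probabilities for planar percolation. \emph{Duke Math. J.} 172, 2023.
\bibitem{kozlov} S. M. Kozlov. Geometric aspects of averaging. \emph{Russian Math. Surveys} 44, 1989.
\bibitem{matheron} G. Matheron. \emph{\'El\'ements pour une th\'eorie des milieux poreux}. Masson, 1967.
\bibitem{mv} S. Muirhead and H. Vanneuville. The sharp phase transition for level set percolation of smooth planar Gaussian fields. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.
\bibitem{nolin} P. Nolin. Near-critical percolation in two dimensions. \emph{Electron. J. Probab.} 13, 2008.
\bibitem{osss} R. O'Donnell, M. Saks, O. Schramm and R. Servedio. Every decision tree has an influential variable. \emph{Proc. 46th IEEE FOCS}, 2005.
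\bibitem{pitt} L. D. Pitt. Positively correlated normal variables are associated. \emph{Ann. Probab.} 10, 1982.
\bibitem{se} B. I. Shklovskii and A. L. Efros. \emph{Electronic Properties of Doped Semiconductors}. Springer, 1984.
\bibitem{sw} S. Smirnov and W. Werner. Critical exponents for two-dimensional percolation. \emph{Math. Res. Lett.} 8, 2001.
\bibitem{shbf} Y. M. Strelniker, S. Havlin, R. Berkovits and A. Frydman. Resistance distribution in the hopping percolation model. \emph{Phys. Rev. E} 72, 2005.
\bibitem{tsgu} A. L. Teckentrup, R. Scheichl, M. B. Giles and E. Ullmann. Further analysis of multilevel Monte Carlo methods for elliptic PDEs with random coefficients. \emph{Numer. Math.} 125, 2013. arXiv:1204.3476.
\end{thebibliography}
\end{document}
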